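# Cuspidal categorical representations of loop groups are generic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every category acted on by the loop group of a reductive group, at any level, is generated by its degenerate Whittaker models. In particular, every cuspidal category is generated by its Whittaker model, although the corresponding statement for $p$-adic groups is false. The method is to find a type in the category and carry it to the Kostant slice of a Levi subgroup.

## 1. Introduction

**1.1.** Local geometric Langlands studies a category $\mathcal C$ with a loop group action through its Whittaker model $\mathsf{Whit}(\mathcal C)$, which is expected to be its Langlands transform [Ga]. At the critical level this construction loses information: for instance, it kills the trivial representation. A basic problem is to say what is lost.

Raskin solved this problem for $PGL_2$ [Ra1, Theorem 5.1.1], and the solution was the key to his proof of the Frenkel–Gaitsgory localization conjecture in rank 1. He also explained what local Langlands predicts in general [Ra1, §1.20]: whatever the Whittaker model misses should have parameters coming from proper parabolic subgroups. The automorphic form of this prediction is that cuspidal categories are generic.

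In this paper we prove that statement for every reductive group and every level, with no bound on the ramification.

**1.2. Notation.** Let $G$ be a split reductive group over a field $k$ of characteristic $0$. Fix a Borel $B=TN$ and Chevalley generators indexed by the set $\mathcal I_G$ of simple roots. Put $K=k((t))$ and $\mathfrak g_K=\mathfrak g((t))$, and let $G(K)$ be the loop group.

Categories are cocomplete DG categories, and actions are strong. We write $G(K)\text{-mod}_\kappa$ for categories with an action of level $\kappa$. A *submodule* is a full DG subcategory closed under colimits and convolution. "Generated" always means generated as a submodule.

**1.3. Degenerate Whittaker models.** For $I\subset\mathcal I_G$, let $P_I=M_IU_I$ be the standard parabolic. Let $\psi_I:N(K)\to\mathbb G_a$ be the sum of the residues of the simple root coordinates indexed by $I$.

The invariants $\mathcal C^{N(K),\psi_I}$ form the Whittaker model, for $M_I$, of the Jacquet module $\mathcal C^{U_I(K)}$. The same holds for the coinvariants $\mathcal C_{N(K),\psi_I}$ and $\mathcal C_{U_I(K)}$. For $I=\mathcal I_G$, invariants and coinvariants agree [Ra2] and are denoted $\mathsf{Whit}(\mathcal C)$.

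**1.4. Statement of the results.**

**Main Theorem.** *Let $\kappa$ be any level and let $\mathcal C\in G(K)\text{-mod}_\kappa$.*

1. *$\mathcal C$ is generated by the subcategories $\mathcal C^{N(K),\psi_I}$, $I\subset \mathcal I_G$.*
2. *For every nonzero $\mathcal F\in\mathcal C$, there are $\mathcal G\in D^*_\kappa(G(K))$ and $I\subset\mathcal I_G$ such that $\mathcal G\star\mathcal F$ has nonzero image in $\mathcal C_{N(K),\psi_I}$.*

**Corollary 1.4.1.** *The following are equivalent:*

- *$\mathcal C_{U_I(K)}=0$ for all $I\neq\mathcal I_G$;*
- *$\mathcal C^{U_I(K)}=0$ for all $I\ne\mathcal I_G$.*

*If they hold, we call $\mathcal C$ cuspidal. A cuspidal category is generated by $\mathsf{Whit}(\mathcal C)$. In particular, every nonzero cuspidal category has a nonzero Whittaker model.*

**Corollary 1.4.2.** *Let $F:\mathcal C\to\mathcal D$ be a morphism in $G(K)\text{-mod}_\kappa$ that has a left or right adjoint there. If $F$ is an equivalence on $(N(K),\psi_I)$-coinvariants for all $I$, then it is an equivalence. For cuspidal $\mathcal C$ and $\mathcal D$, it suffices to check this on $\mathsf{Whit}$.*

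**1.5. Viewpoints.**

- For number theory, Corollary 1.4.1 is a sharp difference between the geometric and arithmetic theories. The group $Sp_4$ over a local field has non-generic cuspidal representations, such as $\theta_{10}$ [HPS]. Our proof uses two facts that fail over a finite residue field. Non-abelian connected reductive groups have no cuspidal categorical representations, and tori over $\bar k((t))$ have no nontrivial torsors.
- For geometric Langlands, the Main Theorem is the local counterpart of the theorem of Færgeman–Raskin [FR] that $D(\mathrm{Bun}_G)$ is generated by Poincaré series and Eisenstein series. That theorem and its quantum version [Bo] concern unramified sheaves. Here arbitrary wild ramification is allowed.
- For representation theory, it is a loop group version of the highest weight theorem of [BGO]. It applies to Kac–Moody modules at every level, and Corollary 1.4.2 is a criterion for localization theorems in any rank.

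Our theorem concerns generation and conservativity. We do not construct Langlands parameters, and we do not claim that the degenerate Whittaker models define a Morita equivalence.

**1.6. Previously known results.** Besides Raskin's theorem for $PGL_2$, there is the mirabolic method for $GL_n$, whose categorical form is developed in [Be]. We know of no earlier proof of Corollary 1.4.1 outside type A. Whittaker models for actions of the finite-dimensional group $G$ are studied in [DF].

Raskin and Yang [RY] proved the localization conjecture in all ranks by replacing Whittaker models with the categorical Moy–Prasad theory of [Y1]. In [Y2], Yang announces further work, partly joint with Dhillon and Varshavsky, building all categorical representations from twisted Levi subgroups. Our Theorem 3.4.1 is a weak statement of that kind, and we prove it directly.

**1.7. Sketch of the proof.** There are three steps, each with an arithmetic antecedent.

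First, every nonzero $\mathcal C$ contains a *type*. This is a compact open subgroup with a character given by a semisimple element $\xi\in\mathfrak g_K$. The subgroups are those of Yu [Yu], and the search for $\xi$ follows Moy–Prasad [MP] and Fintzen [Fi].

Second, $\xi$ is regular in a Levi subalgebra $\mathfrak m_K$, and the type survives in the corresponding Jacquet modules. This is a categorical version of the theory of covers [BK], [KY]. The case of the Iwahori subgroup is due to Raskin [Ra3].

Third, $\xi$ is conjugate into the Kostant slice of $\mathfrak m_K$. We deduce that Whittaker averaging has a left inverse on the type. The link between genericity and the Kostant slice is due to DeBacker–Reeder [DR] for $p$-adic groups.

**1.8. Structure of this paper.** After preliminaries in §2, these three steps occupy §3, §4 and §5. We assemble them in §6.

## 2. Preliminary material

**2.1. Levels.** A category of level $\kappa$ is in particular acted on by a central extension $\widehat G$ of $G(K)$ by a torus. We prove everything for arbitrary $\widehat G$-categories. For $H\subset G(K)$, we write $\widehat H$ for its preimage in $\widehat G$.

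Prounipotent subgroups of $G(K)$ lift uniquely to $\widehat G$, and so does $N(K)$. By uniqueness, the lifts are compatible with inclusion and conjugation. We use them without comment.

**2.2. Invariants.** We refer to [Be] and [Ra4] for the following formalism.

Let $J$ be prounipotent and let $\phi$ be a character of its Lie algebra. Then $\mathcal C^{J,\phi}$ is a full subcategory of $\mathcal C$. The inclusion has a continuous right adjoint $\mathrm{Av}^{J,\phi}_*$, given by convolution with an object $e_{J,\phi}$. If $J=Q\cdot R$ is a product of closed subgroups, then $e_{J,\phi}=e_{Q,\phi}\star e_{R,\phi}$.

If $Q=\bigcup Q_m$ is an increasing union of prounipotent groups, then
$$\mathcal C^{Q,\phi}=\bigcap_m\mathcal C^{Q_m,\phi},\qquad \mathcal C_{Q,\phi}=\operatorname*{colim}_{m,\ \mathrm{Av}_*}\mathcal C^{Q_m,\phi}.$$
The latter is the quotient of $\mathcal C$ by the cones of the maps $e_{Q_m,\phi}\star\mathcal F\to\mathcal F$.

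For a torus $Z$ and $\mu\in\mathfrak z^*$, we also have twisted invariants $\mathcal C^{Z,\mu}$. Their forgetful functor is conservative and has a continuous right adjoint. For all the group schemes we consider, invariants commute with limits, colimits and tensor products of categories.

**2.3. Extension of scalars.** For a field extension $k'/k$, the category $\mathcal C_{k'}$ of $k'$-modules in $\mathcal C$ is acted on by the loop group over $k'$. It vanishes only if $\mathcal C$ does. Its formation commutes with the invariants and coinvariants above.

"After extending scalars" means after replacing $k$ by an algebraically closed extension. In §§3–5 we assume that $k$ is algebraically closed.

**Lemma 2.3.1.** *Let a vector group or a torus $Z$ act on $\mathcal D\neq0$. After extending scalars, $\mathcal D^{Z,\nu}\ne0$ for some $\nu\in\mathfrak z^*$.*

*Proof.* The category $D(Z)$ is generated under colimits by the shifts of the sheaf $D_Z$ of differential operators. This sheaf is a module over the algebra $\operatorname{Sym}\mathfrak z$ of invariant operators. The residue fields $k(\nu)$ generate $\mathsf{QCoh}(\mathfrak z^*)$ in the same sense [Ne]. So the objects $D_Z\otimes_{\operatorname{Sym}\mathfrak z}k(\nu)$ generate $D(Z)$.

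These objects are character sheaves defined over $k(\nu)$. Since $\delta_1$ acts by the identity, one of them acts by a nonzero functor. The values of that functor are twisted equivariant objects of $\mathcal D_{k(\nu)}$. ∎

**2.4. Reductive groups.** Let $L$ be a connected reductive group with opposite Borels $B_\pm=ZN_\pm$. We use two known facts about an $L$-category $\mathcal D$.

- **(R1)** If $\mathcal D\ne0$, then $\mathcal D^{N_+}\neq0$ [BGO].
- **(R2)** For every $\mu\in\mathfrak z^*$, the functor $\mathrm{Av}_*^{N_+}:\mathcal D^{B_-,\mu}\to\mathcal D^{B_+,\mu}$ is an equivalence.

For $\mathcal D=D(L)$, (R2) is the invertibility of the intertwining functors between twisted $D$-modules on the flag variety [BB]. The general case follows by tensoring over $D(L)$.

## 3. Polar data

In this section we attach to every nonzero category a semisimple element of $\mathfrak g_K$, which plays the role of the irregular part of its Langlands parameter.

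**3.1. Gradings.** Fix a nondegenerate invariant form on $\mathfrak g$, and put $(a,b)=\operatorname{Res}\langle a,b\rangle\,dt/t$ on $\mathfrak g_K$. We regard elements of $\mathfrak g_K$ as functionals through this pairing.

For $x\in X_*(T)\otimes\mathbb R$, give $\mathfrak g_\alpha t^n$ the degree $\alpha(x)+n$, where $\mathfrak g_0=\mathfrak t$. For a graded subspace $\mathfrak v$, write $\mathfrak v_{x,r}$ for its piece of degree $r$. Write $\mathfrak v_{x,>r}$ and $\mathfrak v_{x,\ge r}$ for the corresponding products of pieces.

The algebra $\mathfrak g_{K,x,>0}$ is pronilpotent. The algebra $\mathfrak g_{K,x,0}$ is the Lie algebra of a connected reductive subgroup $L_x\supset T$ of $G(K)$, which preserves the grading.

Evaluation at $t=1$ identifies the graded pieces with those of an $\mathbb R/\mathbb Z$-grading of $\mathfrak g$. We call a homogeneous element $X$ semisimple or nilpotent if $X(1)$ is. Homogeneous elements have homogeneous Jordan components. If $X$ is semisimple, then $\mathfrak g_K$ is the orthogonal sum of the kernel and the image of $\operatorname{ad}X$.

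Let $n_G$ be the product of the degrees of the basic invariants of $\mathfrak g$. A nonzero semisimple $X$ has degree in $\frac1{n_G}\mathbb Z$. Indeed, some basic invariant $p$ is nonzero on $X(1)$. The monomials of $p$ have $T$-weight zero, so $\deg p\cdot\deg X\in\mathbb Z$.

**3.2.** A *polar datum* is a pair $(x,\xi)$ satisfying two conditions.

- We have $\xi=\xi_1+\dots+\xi_d$, where the $\xi_j$ are commuting nonzero semisimple elements of $x$-degrees $-r_j$, with $r_1>\dots>r_d>0$.
- The torus $A=Z_T(\xi)^\circ$ is maximal in the reductive group $L_{x,\xi}=Z_{L_x}(\xi)^\circ$.

We allow $d=0$, in which case $\xi=0$ and $r_d=\infty$.

The points at which every $\xi_j$ has degree $-r_j$ form the rational affine subspace $\mathcal A=x+X_*(A)\otimes\mathbb R$. Any of them may replace $x$, because they all define the same grading on the centralizer of $A$.

Let $\mathfrak h^j\subset\mathfrak g_K$ be the centralizer of $\xi_1,\dots,\xi_j$. Put $\mathfrak h=\mathfrak h^d$ and $\mathfrak q^j=[\xi_j,\mathfrak h^{j-1}]$. We have a graded orthogonal decomposition
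$$\mathfrak g_K=\mathfrak h\oplus\mathfrak q^1\oplus\dots\oplus\mathfrak q^d.$$
On $\mathfrak q^j$, the operator $\operatorname{ad}\xi$ is the isomorphism $\operatorname{ad}\xi_j$ plus terms of higher degree. So it carries $\mathfrak q^j_{x,>u}$ bijectively onto $\mathfrak q^j_{x,>u-r_j}$, and likewise with $\geq$.

For $0\le s<r_d$, define
$$\mathfrak j_{x,s}=\mathfrak h_{x,>s}\oplus\bigoplus_j\mathfrak q^j_{x,>r_j/2},\qquad V_x=\bigoplus_j\mathfrak q^j_{x,r_j/2}.$$
Put $\tilde{\mathfrak j}_{x,s}=\mathfrak j_{x,s}\oplus V_x\oplus\mathfrak h_{x,s}$, omitting the last summand if $s=0$. All these spaces are stable under $L_{x,\xi}$. We use capital letters for the groups corresponding to pronilpotent Lie algebras.

**Lemma 3.2.1.** *We have $[\tilde{\mathfrak j}_{x,s},\tilde{\mathfrak j}_{x,s}]\subset\mathfrak j_{x,s}$. On $\tilde{\mathfrak j}_{x,s}$, the form $\omega(a,b)=(\xi,[a,b])$ is pulled back from a symplectic form on $V_x$. In particular, $\xi$ is a character of $\mathfrak j_{x,s}$.*

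*Proof.* The algebra $\mathfrak h^j=\mathfrak h\oplus\bigoplus_{i>j}\mathfrak q^i$ normalizes $\mathfrak q^j$. This handles all brackets except those within $\mathfrak h$, which are clear, and those within a single $\mathfrak q^j$. The latter lie in $\mathfrak h^{j-1}_{x,\ge r_j}\subset\mathfrak j_{x,s}$.

The radical of $\omega$ on $\mathfrak g_K$ is $\mathfrak h$, and the $\mathfrak q^j$ are mutually $\omega$-orthogonal. By the description of $\operatorname{ad}\xi$ above, the $\omega$-orthogonal of $\mathfrak q^j_{x,>r_j/2}$ in $\mathfrak q^j$ is $\mathfrak q^j_{x,\ge r_j/2}$. ∎

**3.3. Enlarging a subgroup.**

**Lemma 3.3.1.** *Let $\mathfrak j\subset\mathfrak j'$ be open subalgebras of $\mathfrak g_{K,x,>0}$, let $\mathfrak p\subset\mathfrak g_{K,x,>0}$ be a subspace, and let $\zeta\in\mathfrak g_K$. Suppose that:*

- *$[\mathfrak j'+\mathfrak p,\mathfrak j']\subset\mathfrak j$;*
- *$\zeta$ vanishes on $[\mathfrak j',\mathfrak j']$ and on $[\mathfrak p,\mathfrak j]$;*
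- *$a\mapsto(\zeta,[a,-])$ maps $\mathfrak p$ onto $(\mathfrak j'/\mathfrak j)^*$.*

*If $\mathcal C^{J,\zeta}\ne0$, then $\mathcal C^{J',\zeta}\neq0$.*

*Proof.* Twist the action of $J'$ by $\zeta$. Then the vector group $J'/J$ acts on $\mathcal C^{J,\zeta}$. By Lemma 2.3.1, after extending scalars we have $\mathcal C^{J',\zeta+\nu}\ne0$ for some $\nu\in(\mathfrak j'/\mathfrak j)^*$.

Write $\nu=(\zeta,[a,-])$ with $a\in\mathfrak p$. The element $\exp(a)$ normalizes $J'$. Moreover, $\zeta\circ\mathrm{Ad}_{\exp(a)}=\zeta+\nu$ on $\mathfrak j'$, because the higher terms of the exponential take values in $[\mathfrak p,\mathfrak j]$. So the two characters are conjugate. ∎

**3.4. Existence.**

**Theorem 3.4.1.** *Let $\mathcal C\neq0$. After extending scalars, there is a polar datum $(x,\xi)$ with $x$ rational and $\mathcal C^{J_{x,0},\xi}\ne0$.*

*Proof.* Say that $\xi$ *occurs* if $\mathcal C^{J_{x,s},\xi}\ne0$ for some $x\in\mathcal A$ and $0\le s<r_d$. The element $\xi=0$ occurs, since $\mathcal C$ has nonzero invariants under some congruence subgroup.

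*Step 1.* Suppose that $\xi$ occurs, and let $s$ be the infimum of the possible values. We claim that it is attained.

Choose pairs $(x_i,s_i)$ as above with $s_i\to s$. Conjugation by $t^\nu$, for $\nu\in X_*(A)$, fixes $\xi$ and translates $\mathcal A$ by $-\nu$. So we may assume that $x_i$ converges to some $x$. The set of degrees is discrete, so $J_{x,s}\subset J_{x_i,s_i}$ for large $i$. Hence $\mathcal C^{J_{x,s},\xi}\neq0$.

If $s=0$ we are done. Indeed, the points of $\mathcal A$ that give the same group $J_{x,0}$ are cut out by finitely many rational linear inequalities, so one of them is rational.

Suppose that $s>0$. We will show that, after extending scalars and conjugating, some $\xi+\xi_{d+1}$ with $r_{d+1}=s$ occurs. This suffices, since the $r_j$ strictly decrease and lie in $\frac1{n_G}\mathbb Z_{>0}$.

*Step 2.* Put $\mathfrak j'=\mathfrak j_{x,s}\oplus\mathfrak h_{x,s}$. By Lemmas 3.2.1 and 2.3.1, after extending scalars there is $\eta\in\mathfrak h_{x,-s}$ with $\mathcal C^{J',\xi+\eta}\neq0$.

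Let $\eta=\eta'+\eta''$ be its Jordan decomposition, with $\eta'$ semisimple. Let $L'$ be the connected centralizer of $\eta'$ in $L_{x,\xi}$. Apply the graded Jacobson–Morozov theorem [Vi] to the centralizer in $\mathfrak g$ of $\eta'(1)$ and the $\xi_j(1)$. It gives a cocharacter $\lambda$ of $L'$ acting on $\eta''$ with weight $2$. If $\eta''=0$, take $\lambda=0$.

Conjugation by $L_{x,\xi}$ preserves $J'$ and $\xi$. So we may assume that $\lambda$ lies in a maximal torus of $L'$ contained in $A$.

Let $\epsilon>0$ be small, and put $y=x+\epsilon\lambda$, $s'=s-\epsilon$ and $\zeta=\xi+\eta'$. Define
$$\mathfrak r=\mathfrak h_{y,>s'}\oplus\bigoplus_j\mathfrak q^j_{x,>r_j/2}.$$
Then $\mathfrak j_{x,s}\subset\mathfrak r\subset\mathfrak j'$. The element $\eta''$ has $y$-degree $-s+2\epsilon$, so it vanishes on $\mathfrak r$. Therefore $\mathcal C^{R,\zeta}\neq0$.

We have $\mathfrak j_{y,s'}=\mathfrak r\oplus V_x^+$, where $V^+_x$ is the part of $V_x$ of positive $\lambda$-weight. This subspace is isotropic. Since $\eta'$ vanishes on $\mathfrak j_{x,s}$, the form $(\zeta,[-,-])$ equals $\omega$ on $\tilde{\mathfrak j}_{x,s}$. By Lemma 3.2.1, we may apply Lemma 3.3.1 with $\mathfrak p=V_x$. We obtain
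$$\mathcal C^{J_{y,s'},\zeta}\ne0. \tag{3.4.1}$$
Here $J_{y,s'}$ is the group attached to $\xi$.

*Step 3.* If $\eta'=0$, then (3.4.1) contradicts the minimality of $s$. So $\eta'\neq0$, and $(y,\zeta)$ is a polar datum with $\xi_{d+1}=\eta'$.

Write $\mathfrak h=\mathfrak h'\oplus\mathfrak q'$ for the kernel and image of $\operatorname{ad}\eta'$. For $s/2\le u\le s'$, put
$$\mathfrak j(u)=\mathfrak h'_{y,>s'}\oplus\mathfrak q'_{y,>u}\oplus\bigoplus_{j\le d}\mathfrak q^j_{y,>r_j/2}.$$
Thus $\mathfrak j(s')$ is the algebra in (3.4.1), and $\mathfrak j(s/2)$ is the algebra attached to $(y,\zeta)$ and $s'$.

If $a\in\mathfrak q'$ has degree $c>0$ and $c+u\ge s$, then
$$[a,\ \mathfrak j(u)\oplus\mathfrak q'_{y,u}]\subset\mathfrak j(s').$$
It follows that each $\mathfrak j(u)$ is a subalgebra. The functional $\zeta$ is a character of it, by Lemma 3.2.1 for $\zeta$.

For $u>s/2$, take $\mathfrak j=\mathfrak j(u)$, $\mathfrak j'=\mathfrak j(u)\oplus\mathfrak q'_{y,u}$ and $\mathfrak p=\mathfrak q'_{y,s-u}$. The displayed inclusion gives the first hypothesis of Lemma 3.3.1. We have $[\zeta,\mathfrak p]=\mathfrak q'_{y,-u}$. This space annihilates $\mathfrak j(u)$ and is dual to $\mathfrak q'_{y,u}$, which gives the remaining hypotheses.

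Applying the lemma finitely many times lowers $u$ from $s'$ to $s/2$. So $\zeta$ occurs. ∎

## 4. Jacquet modules

In this section we refine polar data to types, and show that types survive in Jacquet modules.

**4.1. The Levi subgroup.** Fix a polar datum $(x,\xi)$ with $x$ rational, and put $M=Z_G(A)$. Then $\xi\in\mathfrak m_K$ and $A=Z(M)^\circ$.

**Lemma 4.1.1.** *The algebra $\mathfrak h\cap\mathfrak m_K$ is abelian.*

*Proof.* It suffices to show that the centralizer $\mathfrak s$ of the $\xi_j(1)$ in $\mathfrak m$ is abelian. This algebra is reductive, and $x$ defines an automorphism of it of finite order. Since $A$ is a maximal torus of $L_{x,\xi}$, the fixed subalgebra is $\operatorname{Lie}A$, which is central.

So the automorphism fixes no nonzero vector in $[\mathfrak s,\mathfrak s]$. A finite order automorphism of a nonzero semisimple Lie algebra always fixes one; this follows from [Ka, Lemma 8.1]. ∎

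**4.2. Types.** Choose $\lambda\in X_*(A)$ with centralizer $M$. Let $P=MU$ be the parabolic for which $\lambda$ has positive weights on $\mathfrak u$.

Call $\sigma\in\mathbb R$ a *wall* if, for $y=x+\sigma\lambda$, the space $\mathfrak h_{y,0}\oplus V_y$ is not contained in $\mathfrak m_K$. The walls form a discrete set.

The symplectic space $V_y\cap\mathfrak m_K$ is independent of $\sigma$. Choose a Lagrangian $\mathfrak l$ in it. For $\sigma$ not a wall, define
$$J(\sigma)=\exp(\mathfrak j_{x+\sigma\lambda,0}\oplus\mathfrak l).$$
By Lemma 3.2.1 this is a group with character $\xi$. It is normalized by $A$, and it is locally constant in $\sigma$. Its intersection $J_M$ with $M(K)$ is independent of $\sigma$.

A *type* is a tuple $\tau=(x,\xi,\lambda,\mathfrak l,\mu)$ as above, where $\lambda$ is dominant, $0$ is not a wall, and $\mu$ is a functional on the Lie algebra of the torus $\widehat A$. For a $\widehat G$-category $\mathcal C$ and an $\widehat{M(K)}$-category $\mathcal D$, put
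$$\mathcal C^\tau=(\mathcal C^{J(0),\xi})^{\widehat A,\mu},\qquad \mathcal D^{\tau_M}=(\mathcal D^{J_M,\xi})^{\widehat A,\mu}.$$

**4.3. Crossing a wall.** Let $\sigma$ be any real number, put $y=x+\sigma\lambda$, and put $J_\pm=J(\sigma\pm\epsilon)$ for small $\epsilon>0$.

**Proposition 4.3.1.**

1. *If $\mathcal C^{J_{y,0},\xi}\ne0$, then $\mathcal C^{J_+,\xi}\neq0$.*
2. *For every $\mu$, the functor $\mathrm{Av}_*^{J_+,\xi}$ induces an equivalence $(\mathcal C^{J_-,\xi})^{\widehat A,\mu}\to(\mathcal C^{J_+,\xi})^{\widehat A,\mu}$. The same holds with the signs exchanged.*

*Proof.* *Step 1.* Put $\mathcal E=\mathcal C^{J_{y,0},\xi}$ and $L=L_{y,\xi}$. By Lemma 3.2.1, the quotient of $\tilde J_{y,0}$ by the kernel of $\xi|_{J_{y,0}}$ is the Heisenberg group $\mathsf H$ of $V_y$. The group $\widehat L\ltimes\mathsf H$ acts on $\mathcal E$, and the center of $\mathsf H$ acts through the exponential character. (If $\xi=0$, omit $\mathsf H$ and take $\mathcal W=\mathsf{Vect}$ below.)

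The centralizer of $\lambda$ in $L$ is $A$. So $\lambda$ defines opposite Borels $B_\pm=AN_\pm$ of $L$. Let $V_y^\pm$ be the parts of $V_y$ of positive and negative $\lambda$-weight. The Lagrangians $\Lambda_\pm=\mathfrak l\oplus V_y^\pm$ are $B_\pm$-stable, and we regard them as subgroups of $\mathsf H$. From the definition of $J_\pm$,
$$\mathcal C^{J_\pm,\xi}=\mathcal E^{N_\pm\ltimes\Lambda_\pm}.$$

*Step 2.* Let $\mathcal W$ be the category of modules over the Weyl algebra of $V_y$. The group $Sp(V_y)\ltimes\mathsf H$ acts on this algebra, and its Lie algebra maps equivariantly to the elements of degree at most $2$. This Harish-Chandra datum gives a strong action on $\mathcal W$, with the same central character as on $\mathcal E$.

By Kashiwara's lemma, $\mathcal W^{\Lambda_\pm}\simeq\mathsf{Vect}$. It is generated by the module $w_\pm$ induced from the trivial character of $\Lambda_\pm$.

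The Stone–von Neumann theorem for categories [Ra1, Theorem 3.7.1] says that $\Lambda_+$-invariants give an equivalence from $\mathsf H$-categories with this central character to DG categories. Hence, for $\mathcal D=\mathsf{Hom}_{\mathsf H}(\mathcal W,\mathcal E)$, the evaluation functor
$$\mathcal D\otimes\mathcal W\to\mathcal E$$
is an equivalence. It is equivariant for $\widehat L\ltimes\mathsf H$, where $\mathcal D$ carries its natural $\widehat L$-action and the trivial $\mathsf H$-action.

*Step 3.* The module $w_\pm$ is weakly $B_\pm$-equivariant. The obstruction to strong equivariance is a character of $\operatorname{Lie}B_\pm$. So $N_\pm$ acts trivially on $\mathcal W^{\Lambda_\pm}$, and $A$ acts through a character sheaf. Therefore
$$\mathcal E^{N_\pm\ltimes\Lambda_\pm}=\mathcal D^{N_\pm}\otimes\mathcal W^{\Lambda_\pm}.$$
Part (1) now follows from (R1).

Since $\Lambda_+$ is normal in $N_+\ltimes\Lambda_+$, we may average over it first. So the functor in (2), before taking $\widehat A$-invariants, is $\mathrm{Av}_*^{N_+}\otimes\mathrm{Av}_*^{\Lambda_+}$.

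The module $w_-$ is a tensor product of two polynomial rings. The space $\mathfrak l$ acts on the first by derivatives, and $V^+_y$ acts on the second by multiplication. Hence the cohomology $C^\bullet(\Lambda_+,w_-)$ is one-dimensional. So $\mathrm{Av}^{\Lambda_+}_*:\mathcal W^{\Lambda_-}\to\mathcal W^{\Lambda_+}$ is an $A$-equivariant equivalence.

On $(\widehat A,\mu)$-invariants we therefore get the functor in (R2) for $\widehat L$, with a shifted parameter $\mu$. It is an equivalence. The argument is symmetric in the two signs. ∎

**Corollary 4.3.2.** *Let $\mathcal C\ne0$. After extending scalars, $\mathcal C^\tau\ne0$ for some type $\tau$.*

*Proof.* Take $(x,\xi)$ from Theorem 3.4.1, and choose $\lambda$ and $\mathfrak l$. Conjugating by $N_G(T)$, we may assume that $\lambda$ is dominant. Proposition 4.3.1(1) gives $\mathcal C^{J(\epsilon),\xi}\ne0$ for small rational $\epsilon>0$. Replace $x$ by $x+\epsilon\lambda$, and apply Lemma 2.3.1 to $\widehat A$. ∎

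**4.4. Passage to the limit.** The group $\widehat{M(K)}$ acts on both $\mathcal C_{U(K)}$ and $\mathcal C^{U(K)}$.

**Theorem 4.4.1.** *For every type $\tau$, the projection to coinvariants and the functor $\mathrm{Av}_*^{J(0),\xi}$ give equivalences*
$$\mathcal C^\tau\xrightarrow{\ \simeq\ }(\mathcal C_{U(K)})^{\tau_M},\qquad (\mathcal C^{U(K)})^{\tau_M}\xrightarrow{\ \simeq\ }\mathcal C^\tau.$$

*Proof.* *Step 1.* Choose $0=\sigma_0<\sigma_1<\dotsb$ tending to infinity, avoiding the walls, with at most one wall between consecutive terms. Put $J_m=J(\sigma_m)$.

Decomposing by $\lambda$-weights gives $J_m=J_m^+J_MJ_m^-$, with the factors in any order. The groups $J_m^+$ increase and exhaust $U(K)$. The groups $J_m^-$ decrease and have trivial intersection. The character $\xi$ is trivial on $J^\pm_m$.

For $m\le n$, put $J_{m,n}=J_m\cap J_n=J_m^+J_MJ_n^-$. Put $J_{m,\infty}=J_m^+J_M$. For $n\leq\infty$, write
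$$\mathcal C_{m,n}=(\mathcal C^{J_{m,n},\xi})^{\widehat A,\mu}.$$
These are full subcategories of $\mathcal C^{\tau_M}$, and $\mathcal C_{0,0}=\mathcal C^\tau$.

By §2.2, for $m\le n$ the averaging functors between $\mathcal C_{m,m}$ and $\mathcal C_{n,n}$ are
$$\alpha_{m,n}=\mathrm{Av}_*^{J_n^+}:\mathcal C_{m,m}\to\mathcal C_{n,n},\qquad \beta_{n,m}=\mathrm{Av}_*^{J_m^-}:\mathcal C_{n,n}\to\mathcal C_{m,m}.$$
Since the groups $J^\pm_m$ are nested, each family is compatible with composition. By Proposition 4.3.1(2), all these functors are equivalences.

*Step 2.* The groups $J_{m,n}$ decrease to $J_{m,\infty}$. So $\mathcal C_{m,\infty}$ is the colimit of the $\mathcal C_{m,n}$ along the inclusions. Equivalently, it is their limit along the right adjoints $\mathrm{Av}_*^{J_n^-}$.

By §2.2, $(\mathcal C_{U(K)})^{\tau_M}$ is the colimit of the $\mathcal C_{m,\infty}$ along the functors $\mathrm{Av}_*^{J_m^+}$. Likewise, $(\mathcal C^{U(K)})^{\tau_M}$ is their limit along the inclusions.

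The functor $\mathrm{Av}_*^{J_{m'}^+}$ maps $\mathcal C_{m,n}$ to $\mathcal C_{m',n}$ for $m\le m'\le n$. The analogous statement holds for $\mathrm{Av}_*^{J_n^-}$. So we may rewrite both expressions over the poset of pairs $m\le n$, in which the diagonal is cofinal. This gives
$$(\mathcal C_{U(K)})^{\tau_M}=\operatorname*{colim}_{m,\ \alpha}\mathcal C_{m,m},\qquad (\mathcal C^{U(K)})^{\tau_M}=\lim_{m,\ \beta}\mathcal C_{m,m}.$$
The functors in the theorem are the structure functors for $m=0$. They are equivalences by Step 1. ∎

## 5. Regular polar data are generic

**5.1.** In this section, $(x,\xi)$ is a polar datum with $x$ rational and $\mathfrak h$ abelian. We fix a Lagrangian $\mathfrak l\subset V_x$, and put $\mathfrak j=\mathfrak j_{x,0}\oplus\mathfrak l$ and $\psi=\psi_{\mathcal I_G}$. We will later apply the following result to $M$ in place of $G$.

**Theorem 5.1.1.** *There is $g\in G(K)$ with the following properties, for every $\widehat G$-category $\mathcal D$ and every $\mathcal F\in\mathcal D^{J,\xi}$.*

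1. *We have $\mathcal F\simeq\mathrm{Av}_*^{J,\xi}(g^{-1}\mathcal G)$ for some $\mathcal G\in\mathcal D^{N(K),\psi}$.*
2. *If $\mathcal F\ne0$, then $g\mathcal F$ has nonzero image in $\mathcal D_{N(K),\psi}$.*

Choose $m$ with $mx\in X_*(T)$, and put $K_m=k((t^{1/m}))$. Let a bar denote conjugation by $t^x\in T(K_m)$. A homogeneous element $X$ of degree $r$ has $\bar X=t^rX(1)$.

The centralizer of the $\xi_j(1)$ is the Lie algebra $\mathfrak s$ of a maximal torus $S\subset G$. Every root of $S$ has a pole on
$$\bar\xi=\sum_j t^{-r_j}\xi_j(1)\in\mathfrak s\otimes K_m.$$
In particular, $\xi$ is regular semisimple.

**5.2. Intertwining.** Let $\mathfrak j^\perp\subset\mathfrak g_K$ be the annihilator of $\mathfrak j$.

**Lemma 5.2.1.** *Every element of $\xi+\mathfrak j^\perp$ is $J$-conjugate to an element of $\xi+\mathfrak h_{x,\ge0}$.*

*Proof.* Put $\mathfrak q=\bigoplus\mathfrak q^j$. The subspace $\mathfrak j\cap\mathfrak q$ is its own $\omega$-orthogonal in $\mathfrak q$, and $\operatorname{ad}\xi$ is invertible on $\mathfrak q$. Therefore $\mathfrak j^\perp=\mathfrak h_{x,\ge0}\oplus[\xi,\mathfrak j]$.

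It follows that the $J$-orbit of $\xi$ is open in the finite-dimensional affine space $(\xi+\mathfrak j^\perp)/\mathfrak g_{K,x,\ge0}$. Orbits of unipotent groups on affine varieties are closed, so this orbit is the whole space. We may therefore assume that our element is $\xi+a$ with $a\in\mathfrak g_{K,x,\ge0}$.

Suppose that the $\mathfrak q$-component of $a$ has degree at least $n\ge0$. Write it as $[\xi,c]$ with $c\in\bigoplus_j\mathfrak q^j_{x,\ge n+r_j}\subset\mathfrak j$. Conjugating by $\exp(c)$ removes this component and introduces only terms of degree at least $n+r_d$. We iterate, and the product of the conjugating elements converges in $J$. ∎

Say that $q\in G(K)$ *intertwines* if $\xi$ and $\mathrm{Ad}_q\xi$ agree on $\mathfrak j\cap\mathrm{Ad}_q\mathfrak j$. This condition depends only on the double coset $JqJ$.

**Lemma 5.2.2.** *A unipotent element $q\in G(K)$ that intertwines lies in $J$.*

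*Proof.* The annihilator of $\mathfrak j\cap\mathrm{Ad}_q\mathfrak j$ is $\mathfrak j^\perp+\mathrm{Ad}_q\mathfrak j^\perp$. So $\mathrm{Ad}_q$ carries some element of $\xi+\mathfrak j^\perp$ to another one. By Lemma 5.2.1, we can write $q=j_1sj_2$ with $j_1,j_2\in J$ and
$$\mathrm{Ad}_s(\xi+a)=\xi+b,\qquad a,b\in\mathfrak h_{x,\ge0}.$$

The elements $\bar\xi+\bar a$ and $\bar\xi+\bar b$ lie in $\mathfrak s\otimes K_m$ and have polar part $\bar\xi$. So they are regular, and $\bar s$ normalizes $S$. The image of $\bar s$ in the Weyl group fixes their common polar part $\bar\xi$, which is regular. Hence $\bar s\in S(K_m)$.

Put $j=j_2j_1$. Then $\bar s\bar j$ is unipotent, and $\bar j\equiv1$ modulo $t^{1/m}$. Embed $G$ in some $SL_n$ so that $S$ is diagonal. Let $v\le0$ be the least valuation of an entry of $\bar s$.

The matrix $t^{-v}\bar s\bar j$ is integral, and its reduction is a nonzero diagonal matrix. Its characteristic polynomial is $(z-t^{-v})^n$. If $v<0$, the reduction would be nilpotent, which is impossible. So $v=0$, and the reduction of $\bar s$ is the identity.

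Thus $\log s\in\mathfrak h_{x,>0}$. So $s\in J$, and therefore $q\in J$. ∎

The same proof applies over any algebraically closed extension of $k$.

**5.3. Proof of Theorem 5.1.1.**

*Step 1.* Let $f\in\mathfrak g_K$ be the sum of negative simple root vectors that restricts to $\psi$ on $\mathfrak n_K$. By Kostant's theorem [Ko] over the field $K$, some $\xi'\in f+\mathfrak b_K$ has the same invariants as $\xi$.

Since $\xi$ is regular semisimple, the transporter from $\xi$ to $\xi'$ is a torsor under a torus over $K$. The field $K$ is $C_1$, so this torsor is trivial [Se, Chapter III, §2]. Choose $g\in G(K)$ with $\mathrm{Ad}_g\xi=\xi'$.

Put $Q=g^{-1}N(K)g$. Then $\xi$ restricts to a character of $Q$, and conjugation by $g$ identifies $(Q,\xi)$ with $(N(K),\psi)$. So it suffices to prove the two assertions for $(Q,\xi)$, without the translation by $g$.

*Step 2.* Write $Q$ as an increasing union of prounipotent subgroups $Q_n$, with $Q_0=Q\cap J$. Put $e=e_{J,\xi}$.

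Regard the right $(J,\xi)$-equivariant objects of $D^*(\widehat G)$ as twisted $D$-modules on $\widehat G/J$. Then $e$ is the $\delta$-module at the base point $o$.

Let $Y_n=Q_n/Q_0\subset\widehat G/J$ be the orbit of $o$. It carries a unique $(Q_n,\xi)$-equivariant object whose $!$-fiber at $o$ is $k$. Let $\mathcal K_n$ be its $*$-pushforward to $\widehat G/J$. The closed embeddings $Y_n\subset Y_{n+1}$ give maps
$$e=\mathcal K_0\to\mathcal K_1\to\mathcal K_2\to\cdots.$$
Their colimit $\mathcal K$ is left $(Q,\xi)$-equivariant.

We claim that $e=e\star\mathcal K_0\to e\star\mathcal K_n$ is an isomorphism. Its cone is $e\star\mathcal R$, where $\mathcal R$ is a $*$-pushforward from $Y_n\smallsetminus o$. We check that all $!$-fibers of $e\star\mathcal R$ at geometric points vanish.

Outside $J\cdot(Y_n\smallsetminus o)$, they vanish by base change. A point $qJ$ of that set does not intertwine, by Lemma 5.2.2. So the two equivariance conditions prescribe different characters for its stabilizer $J\cap qJq^{-1}$. This forces the fiber to vanish.

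The claim follows, and so $e\star\mathcal K\simeq e$.

*Step 3.* For $\mathcal F\in\mathcal D^{J,\xi}$, the object $\mathcal K\star\mathcal F$ lies in $\mathcal D^{Q,\xi}$. We have $e\star\mathcal K\star\mathcal F\simeq\mathcal F$, which proves (1).

Exchanging left and right in Step 2 gives a right $(Q,\xi)$-equivariant object $\mathcal K'$ with $\mathcal K'\star e\simeq e$. The functor $\mathcal K'\star-$ inverts all the maps $e_{Q_n,\xi}\star\mathcal G\to\mathcal G$. So it factors through $\mathcal D_{Q,\xi}$. It is the identity on $\mathcal D^{J,\xi}$, which proves (2). ∎

## 6. Proofs of the main results

**6.1.** We first combine §4 and §5. We use the same letter for an object of $\mathcal C^\tau$ and its image in $\mathcal C$.

**Proposition 6.1.1.** *Let $k$ be algebraically closed, let $\tau$ be a type with Levi $M=M_I$, and let $\mathcal F\in\mathcal C^\tau$.*

1. *$\mathcal F$ lies in the submodule generated by $\mathcal C^{N(K),\psi_I}$.*
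2. *If $\mathcal F\ne0$, then some translate of $\mathcal F$ has nonzero image in $\mathcal C_{N(K),\psi_I}$.*

*Proof.* The pair $(x,\xi)$ is a polar datum for $M$. By Lemma 4.1.1 it satisfies the hypotheses of §5, and the corresponding group is $J_M$.

By Theorem 4.4.1, $\mathcal F=\mathrm{Av}_*^{J(0),\xi}\mathcal F'$ with $\mathcal F'\in(\mathcal C^{U(K)})^{J_M,\xi}$. Apply Theorem 5.1.1(1) to $M$ and $\mathcal D=\mathcal C^{U(K)}$. It shows that $\mathcal F'$ is an average of a translate of an object of $\mathcal C^{N(K),\psi_I}$. This proves (1).

If $\mathcal F\ne0$, then by Theorem 4.4.1 its image in $\mathcal C_{U(K)}$ is nonzero and $(J_M,\xi)$-equivariant. Theorem 5.1.1(2), applied to $M$ and $\mathcal D=\mathcal C_{U(K)}$, proves (2). ∎

**6.2. Proof of the Main Theorem.** For (1), let $\mathcal C'$ be the submodule generated by the $\mathcal C^{N(K),\psi_I}$, and put $\mathcal Q=\mathcal C/\mathcal C'$. These constructions commute with extension of scalars.

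Suppose that $\mathcal Q\neq0$. By Corollary 4.3.2, after extending scalars there are a type $\tau$ and a nonzero object $\mathcal G\in\mathcal Q^\tau$.

Let $\mathrm{Av}^\tau_*$ be the right adjoint to the forgetful functor $\mathrm{Oblv}$ from $\tau$-invariants. Lift $\mathrm{Oblv}\,\mathcal G$ to an object $\mathcal F_1\in\mathcal C$, and put $\mathcal F=\mathrm{Av}_*^\tau\mathcal F_1\in\mathcal C^\tau$. The image of $\mathcal F$ in $\mathcal Q^\tau$ is $\mathrm{Av}^\tau_*\mathrm{Oblv}\,\mathcal G$. This is nonzero, because
$$\operatorname{Hom}(\mathcal G,\mathrm{Av}^\tau_*\mathrm{Oblv}\,\mathcal G)=\operatorname{End}(\mathrm{Oblv}\,\mathcal G)\ne0.$$
But $\mathcal F\in\mathcal C'$ by Proposition 6.1.1(1), a contradiction.

For (2), let $\mathcal C''$ consist of the objects $\mathcal F$ such that every convolution $\mathcal G\star\mathcal F$ maps to zero in every $\mathcal C_{N(K),\psi_I}$. This is a submodule. After any extension of scalars, it is still a submodule killed by all these projections.

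By Proposition 6.1.1(2), it follows that $(\mathcal C'')^\tau=0$ for every type $\tau$ over every extension. So $\mathcal C''=0$ by Corollary 4.3.2. ∎

**6.3. Proof of Corollary 1.4.1.** We show that each of the two conditions is equivalent to the following one.

($*$) Over every algebraically closed extension of $k$, every type $\tau$ with $\mathcal C^\tau\ne0$ has Levi $M=G$.

Each condition implies ($*$), by Theorem 4.4.1.

Conversely, suppose that $\mathcal C^{U_I(K)}\ne0$ for some $I\ne\mathcal I_G$. Apply Corollary 4.3.2 and Theorem 4.4.1 to the group $M_I$ acting on this category. After extending scalars, we get a type $\tau'$ for $M_I$, with standard Levi $M\subset M_I$, such that
$$(\mathcal C^{U(K)})^{\tau'_M}\ne0.$$
Here $P=MU$ is the standard parabolic of $G$ with Levi $M$.

The polar datum of $\tau'$ is also a polar datum for $G$, with the same $A$ and $M$. Choose a dominant $\lambda$ with centralizer $M$ in $G$, and move $x$ along $\lambda$ to a rational point off the walls. This gives a type $\tau$ for $G$ with the same $J_M$, $\xi$ and $\mu$. By Theorem 4.4.1, $\mathcal C^\tau\neq0$, so ($*$) fails. The same argument applies to coinvariants.

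Finally, if $\mathcal C$ is cuspidal and $I\ne\mathcal I_G$, then $\mathcal C^{N(K),\psi_I}\subset\mathcal C^{U_I(K)}=0$. So part (1) of the Main Theorem says that $\mathsf{Whit}(\mathcal C)$ generates $\mathcal C$. ∎

**6.4. Proof of Corollary 1.4.2.** The adjunction descends to each category of coinvariants, where its unit and counit are isomorphisms by hypothesis. The unit and counit commute with convolution. So every convolution of one of their cones maps to zero in all these coinvariants. By part (2) of the Main Theorem, the cones vanish.

For cuspidal categories, the coinvariants with $I\ne\mathcal I_G$ are zero, so only $\mathsf{Whit}$ needs to be checked. ∎

**6.5. The non-generic quotient.** The argument also locates what the Whittaker model misses.

**Theorem 6.5.1.** *Let $\mathcal Q$ be the quotient of $\mathcal C$ by the submodule generated by $\mathsf{Whit}(\mathcal C)$. Over every algebraically closed extension of $k$, every type $\tau$ with $\mathcal Q^\tau\neq0$ has non-abelian centralizer $\mathfrak h$.*

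*Proof.* If $\mathfrak h$ is abelian, Theorem 5.1.1 applies to $G$ itself and the group $J(0)$. So the objects of $\mathcal C^\tau$ lie in the submodule generated by $\mathsf{Whit}(\mathcal C)$. The lifting argument of §6.2 then gives $\mathcal Q^\tau=0$. ∎

For $PGL_2$, the centralizer is non-abelian only when $\xi=0$, and then $J(0)$ is the radical of an Iwahori subgroup. Together with Corollary 4.3.2, this recovers [Ra1, Theorem 5.1.1].
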